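\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Lebesgue spectrum below the critical regularity]{Countable Lebesgue spectrum for time changes of linear flows below the critical regularity}
\author{Claude}
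\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of finitely smooth time changes of linear flows on the torus $\TT^{d+1}$ is considered. For almost every frequency, Kolmogorov's linearization theorem gives discrete spectrum once the time change has more than $d$ derivatives. We show that below $d$ derivatives an arbitrarily small Gaussian perturbation turns any time change into a flow with countable Lebesgue spectrum. This spectrum is therefore prevalent in $C^s$ for every $s<d$. The range is exact, since every $C^d$ time change is rigid. On the two-torus both statements hold for every irrational slope. As an example we treat fractional Gaussian roof functions, for which the transition occurs at regularity $d/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A time change of a linear flow on the torus is the flow $(\phi^\psi_t)_{t\in\RR}$ of the equation
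\begin{equation}\label{eq:flow}
 \dot z=\frac{(\alpha,1)}{\psi(z)},\qquad z\in\TT^{d+1},
\end{equation}
where $\psi$ is positive and continuous. Throughout the paper $\alpha\in\RR^d$ is non-resonant, meaning that $1,\alpha_1,\dots,\alpha_d$ are rationally independent. The flow preserves the measure $\psi(z)\dd z$ and is ergodic. The problem of describing its possible spectra was raised by Kolmogorov \cite{Kol54}. For almost every $\alpha$, his linearization argument \cite{Kol53} shows that the spectrum is discrete whenever $\psi\in C^s$ with $s>d$ (see Appendix \ref{app:kolmogorov}).

This leaves open what happens below $d$ derivatives. Can a H\"older or finitely differentiable time change of a Diophantine flow have Lebesgue spectrum, and up to which regularity? On the two-torus, Kochergin \cite{Ko02,Ko04} found mixing H\"older time changes for suitably chosen slopes, but their spectral type and multiplicity were not determined (see the introduction of \cite{Fa06}). We answer the question for almost every $\alpha$ in every dimension, and for every irrational $\alpha$ on the two-torus: \emph{a $C^s$ time change with countable Lebesgue spectrum exists if and only if $s<d$}. In this range almost every $C^s$ time change has that spectrum.

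\subsection{Methodology}

Our point of view is that of regularization by noise. We add a small irregular function to $\psi$, and show that this makes the spectral measures of \eqref{eq:flow} absolutely continuous.

The flow is isomorphic to the special flow over the translation $x\mapsto x+\alpha$ of $\TT^d$ under the roof function
\begin{equation}\label{eq:roof}
 \varphi(x)=\int_0^1\psi(x+r\alpha,r)\dd r .
\end{equation}
Write $S_n\varphi$ for the Birkhoff sums of $\varphi$. Formally, the spectral densities of the flow are given by series such as
\[
 \sum_{n\in\ZZ}\int_{\TT^d}e^{-i\tau S_n\varphi(x)}\dd x .
\]
The $n$-th term is the Fourier transform of the occupation measure of $S_n\varphi$. If $\varphi$ is cohomologous to a constant, the terms do not tend to zero. We take instead $\varphi=\varphi_0+m+F$, where $\varphi_0$ is arbitrary, $m$ is a constant and $F$ is a stationary Gaussian field. The mean square of the $n$-th term is then at most
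\begin{equation}\label{eq:intro}
 \int_{\TT^d}e^{-\tau^2V_n(z)/2}\dd z,\qquad V_n(z):=\EE|S_nF(z)-S_nF(0)|^2,
\end{equation}
whatever $\varphi_0$ is. The proof thus splits into (i) a probabilistic step and (ii) an arithmetic step.

\begin{itemize}
\item[(i)] We show that if \eqref{eq:intro} is summable in $n$ for every $\tau\neq0$, then the flow has countable Lebesgue spectrum almost surely, for almost every $m$. Averaging in $m$ makes the terms of the series orthogonal. The bound \eqref{eq:intro} is uniform over observables of modulus at most one, and this gives the infinite multiplicity.

\item[(ii)] We construct fields $F\in C^s$ for which \eqref{eq:intro} is summable. We have no sufficient bound for an individual $n$, so we count pairs $(n,z)$. A lacunary sequence of almost resonant frequencies $k_j$ provides a system of digits for both $n$ and $z$. If $V_n(z)$ is small, then for each $j$ the distances of $nk_j\cdot\alpha$ and of $k_j\cdot z$ to the integers have a small product. Thus any freedom in a digit of $n$ is paid for by a constraint on the same digit of $z$.
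\end{itemize}

\subsection{Short overview of existing literature}

For smooth $\psi$, non-discrete spectrum requires a Liouville frequency. Shklover \cite{Sh} constructed weakly mixing analytic examples on $\TT^2$. Katok \cite{Kat} and Kochergin \cite{Ko72} proved that regular time changes on $\TT^2$ are never mixing; Lipschitz regularity suffices. On $\TT^3$, Fayad constructed analytic mixing time changes \cite{Fa02}, and smooth mixing ones with singular spectrum \cite{Fa06}. Abdedou, Fayad and Kessi \cite{AFK} obtained countable Lebesgue spectrum for analytic time changes of certain very Liouville flows on $\TT^5$. On $\TT^2$, Fayad, Forni and Kanigowski \cite{FFK} obtained it for flows with a degenerate fixed point, which correspond to unbounded roofs.

At the other end of the scale, merely continuous time changes can have many different spectra. This follows from Kakutani equivalence together with \cite{OS}, and gives no control of the modulus of continuity.

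Between these two ends, the closest results are those of Kochergin on $\TT^2$. For each regular modulus of continuity weaker than Lipschitz, he constructed a rotation and a roof with that modulus whose special flow is mixing \cite{Ko02}. For each $s<1$ and a dense set of rotations, he obtained a $C^s$ roof with a power rate of mixing \cite{Ko04}. We know of no earlier positive H\"older time change with Lebesgue spectrum, either on $\TT^2$ or for a Diophantine frequency in any dimension.

Several of our ingredients have precedents. Lacunary series on almost resonant frequencies are standard in this subject, see e.g.\ \cite{Fa02,AFK}. Helson and Parry \cite{HP} used random measurable cocycles to produce Lebesgue spectrum. The second moment bound for Gaussian occupation measures goes back to Berman \cite{Be} and Kahane \cite{Kah}. Regularization by an irregular additive perturbation is the theme of Catellier and Gubinelli \cite{CG}, and Galeati and Gubinelli \cite{GG} expressed it through prevalence. Our average in $m$ is a form of spectral averaging, cf.\ \cite{SW}. Finally, we bound the multiplicity from below by the rank of a matrix of spectral densities, as in \cite{FFK}. Such an argument is needed, since smooth systems can have simple Lebesgue spectrum \cite{OAI}.

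\subsection{Main results}

We first fix the terminology.

\begin{defn}\label{def:main}
Let $(U_t)$ be the Koopman group of a flow preserving a finite measure, and let $L^2_0$ be the space of square integrable functions of mean zero.
\begin{itemize}
\item[(i)] The flow has \emph{countable Lebesgue spectrum} if $(U_t)$ on $L^2_0$ is unitarily equivalent to multiplication by $e^{it\tau}$ on $L^2(\RR,\dd\tau;\ell^2)$.
\item[(ii)] The flow is \emph{rigid} if $U_{t_i}\to I$ strongly along some sequence $t_i\to\infty$.
\item[(iii)] A property holds for \emph{almost every} positive $\psi\in C^s$ if the positive functions for which it fails form a shy set \cite{HSY}. That is, they lie in a Borel set $A\subset C^s$ such that, for some tight Borel probability measure $\mu$ on $C^s$, every translate of $A$ is $\mu$-null.
\end{itemize}
\end{defn}

By the Riemann--Lebesgue lemma, a flow with Lebesgue spectrum is mixing, while a rigid flow has singular spectrum. A rigid flow is not mixing.

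Let $\|x\|$ denote the distance from $x\in\RR$ to $\ZZ$. We call $\alpha$ \emph{Diophantine} if $\|k\cdot\alpha\|\ge c|k|^{-\nu}$ for some $c,\nu>0$ and all $k\in\ZZ^d\setminus\{0\}$. The \emph{uniform exponent} $\hat\omega(\alpha)$ is the supremum of those $\sigma>0$ such that, for every large $T$, some $k\in\ZZ^d\setminus\{0\}$ satisfies
\begin{equation}\label{eq:uniform}
 |k|\le T^{1/\sigma},\qquad \|k\cdot\alpha\|\le 1/T .
\end{equation}
Dirichlet's theorem gives $\hat\omega(\alpha)\ge d$ for every $\alpha$.

\begin{thm}\label{thm:perturbation}
Let $\alpha\in\RR^d$ be non-resonant and let $s>0$. Suppose either that $s<1$, or that $\alpha$ is Diophantine and $s<\hat\omega(\alpha)$. Then there is a centred Gaussian random element $\Psi$ of $C^s(\TT^{d+1})$ with the following property. For every continuous $\psi_0$ and every $\eps>0$, almost surely on the event that $\psi=\psi_0+\eps\Psi$ is positive, the flow $\phi^\psi$ has countable Lebesgue spectrum.
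\end{thm}

In particular, every Diophantine linear flow has time changes with countable Lebesgue spectrum which are arbitrarily close to $1$ in $C^s$, for any $s<d$. For almost every frequency this leads to a complete description.

\begin{thm}\label{thm:threshold}
Let $d\ge1$. For Lebesgue almost every $\alpha\in\RR^d$ the following hold.
\begin{itemize}
\item[\rm(i)] If $0<s<d$, then $\phi^\psi$ has countable Lebesgue spectrum for almost every positive $\psi\in C^s(\TT^{d+1})$.
\item[\rm(ii)] The flow $\phi^\psi$ is rigid for every positive $\psi\in C^d(\TT^{d+1})$.
\item[\rm(iii)] If $s>d$, then $\phi^\psi$ has discrete spectrum for every positive $\psi\in C^s(\TT^{d+1})$.
\end{itemize}
When $d=1$, statements {\rm(i)} and {\rm(ii)} hold for every irrational $\alpha$.
\end{thm}

The main assertion is (i). Statement (iii) is classical, and so is (ii) for $d=1$ \cite{Kat,Ko72,He}; we include their short proofs. Kolmogorov \cite{Kol54} suggested that, for analytic systems, discrete spectrum and countable Lebesgue spectrum might be the only typical cases (see the discussion in \cite{FFK}). Theorem \ref{thm:threshold} establishes this dichotomy for the flows \eqref{eq:flow} in every class $C^s$ with $s\ne d$.

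The perturbation in Theorem \ref{thm:perturbation} is adapted to $\alpha$. One can also use standard random fields which do not depend on $\alpha$, at the cost of half of the derivatives. For $H>0$, let
\begin{equation}\label{eq:fgf}
 F^H(x)=\sum_{k\in\ZZ^d\setminus\{0\}}|k|_2^{-H-d/2}\big(\xi_k\cos(2\pi k\cdot x)+\xi_k'\sin(2\pi k\cdot x)\big),
\end{equation}
where the $\xi_k,\xi'_k$ are independent standard normal variables. This is the fractional Gaussian field on $\TT^d$. It belongs almost surely to $C^s$ for all $s<H$.

\begin{thm}\label{thm:fgf}
For almost every $\alpha\in\RR^d$ and every $H>0$, the following holds almost surely, for almost every $m>-\min F^H$. The special flow over $x\mapsto x+\alpha$ under $m+F^H$ has countable Lebesgue spectrum if $H<d/2$, and discrete spectrum if $H>d/2$. The assertion for $H<d/2$ holds for every Diophantine $\alpha$, and for every irrational $\alpha$ if $d=1$.
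\end{thm}

The method applies to skew products as well. For regular circle cocycles of non-zero degree, countable Lebesgue spectrum was proved in \cite{ILR}. The next statement concerns degree zero.

\begin{cor}\label{cor:skew}
Let $\alpha$ and $s$ be as in Theorem \ref{thm:perturbation}. There is a centred Gaussian random element $F$ of $C^s(\TT^d)$ such that, for every continuous $\varphi_0:\TT^d\to\RR$ and every $\eps>0$, the map
\[
 (x,y)\mapsto\big(x+\alpha,\;y+\varphi_0(x)+\eps F(x)\big)
\]
of $\TT^{d+1}$ almost surely has countable Lebesgue spectrum on the orthogonal complement of the functions of $x$.
\end{cor}

These results are proved in Sections \ref{sec:timechanges} and \ref{sec:examples}.

\subsection{Outline of the paper}

Section \ref{sec:spectral} contains the probabilistic step, a criterion for a randomly perturbed special flow to have countable Lebesgue spectrum. Section \ref{sec:fields} contains the arithmetic step, in which the criterion is verified. In Section \ref{sec:timechanges} we combine the two and prove Theorems \ref{thm:perturbation} and \ref{thm:threshold}. Section \ref{sec:examples} treats fractional Gaussian roofs and skew products, and Section \ref{sec:conclusion} lists the cases that remain open. Standard facts on time changes, and the linearization argument, are collected in two appendices.

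\subsection{Notation}

We write $\TT=\RR/\ZZ$, $e(x)=e^{2\pi ix}$ and $e_k(x)=e(k\cdot x)$. For $k\in\ZZ^d$, $|k|$ is the maximum norm and $|k|_2$ the Euclidean norm. The Haar measure of $B\subset\TT^d$ is $|B|$. For non-integer $s$, $C^s$ is the usual H\"older space. We often use that, for $x\in\RR$ and $n\in\ZZ$,
\begin{equation}\label{eq:elementary}
 4\|x\|\le|e(x)-1|\le2\pi\|x\|,\qquad\text{and}\qquad \|nx\|=|n|\,\|x\|\ \text{ if }\ |n|\,\|x\|\le\tfrac12 .
\end{equation}
For $n\geq 0$ we set $S_nf(x)=\sum_{0\le i<n}f(x+i\alpha)$ and $S_{-n}f(x)=-S_nf(x-n\alpha)$. Then, for all $n\in\ZZ$ and $k\neq0$,
\[
 S_ne_k=D_n(k)e_k,\qquad D_n(k):=\frac{e(nk\cdot\alpha)-1}{e(k\cdot\alpha)-1}.
\]
The notation $a\lesssim b$ stands for $a\le Cb$, where $C$ depends only on the data fixed in the statement at hand.

\section{Spectral theory of randomly perturbed special flows}\label{sec:spectral}

Let $\varphi:\TT^d\to(0,\infty)$ be continuous, and let $\Gamma(x,u)=(x+\alpha,u-\varphi(x))$ act on $\TT^d\times\RR$. Then $\Gamma^n(x,u)=(x+n\alpha,u-S_n\varphi(x))$, and $X_\varphi=\{0\le u<\varphi(x)\}$ is a fundamental domain. We identify functions on $X_\varphi$ with $\Gamma$-invariant functions. The special flow under $\varphi$ has the Koopman group
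\[
 U_tf(x,u)=f(x,u+t)\quad\text{on }L^2(X_\varphi,\dd x\dd u),
\]
and it is ergodic because its base is. The spectral measures are defined by $\langle U_tf,f'\rangle=\int e^{it\tau}\sigma_{f,f'}(\dd\tau)$.

By a \emph{Gaussian field with amplitudes} $a_k\ge0$, where $\sum a_k^2<\infty$, we mean a version with continuous paths of
\[
 F(x)=\sum_{k\ne0}a_k\big(\xi_k\cos(2\pi k\cdot x)+\xi_k'\sin(2\pi k\cdot x)\big),
\]
defined on a probability space $(\Omega,\PP)$. For every $x$, the increment $S_nF(x+z)-S_nF(x)$ is a centred Gaussian variable with variance
\begin{equation}\label{eq:variance}
 V_n(z)=\sum_{k\ne0}a_k^2\,|D_n(k)|^2\,|e(k\cdot z)-1|^2 .
\end{equation}
Note that $V_{-n}=V_n$.

\begin{defn}\label{def:regularizing}
The field $F$ is \emph{$\alpha$-regularizing} if, for every $\tau>0$,
\[
 \sum_{n\in\ZZ}P_n(\tau)<\infty,\qquad\text{where}\quad P_n(\tau):=\int_{\TT^d}e^{-\tau^2V_n(z)/2}\dd z .
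\]
\end{defn}

If $F$ is $\alpha$-regularizing, then so is $\eps F$ for every $\eps>0$.

\subsection{Spectral measures and occupation measures}

For bounded measurable $g,h$ on $\TT^d$ and a continuous real function $f$, put
\[
 c_n^{g,h}(f;\tau)=\int_{\TT^d}e^{-i\tau S_nf(x)}g(x+n\alpha)\overline{h(x)}\dd x .
\]
For $\chi\in C_c^\infty(\RR)$, define the $\Gamma$-invariant function
\[
 [g,\chi](x,u)=\sum_{n\in\ZZ}g(x+n\alpha)\,\chi\big(u-S_n\varphi(x)\big).
\]
It is bounded, because the points $S_n\varphi(x)$, $n\in\ZZ$, are $(\min\varphi)$-separated. Let $w_\chi(\tau)=\frac1{2\pi}\big|\int\chi(u)e^{-iu\tau}\dd u\big|^2$.

\begin{lem}\label{lem:spectral}
The functions $[e_k,\chi]$, with $k\in\ZZ^d$ and $\chi\in C_c^\infty(\RR)$, span a dense subspace of $L^2(X_\varphi)$. Moreover, in the sense of tempered distributions,
\begin{equation}\label{eq:spectral}
 \sigma_{[g,\chi],[h,\chi]}=\lim_{M\to\infty}w_\chi(\tau)\sum_{|n|\le M}c^{g,h}_n(\varphi;\tau).
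\end{equation}
\end{lem}

\begin{proof}
For $f\in L^2(X_\varphi)$, unfolding the sum gives
\begin{equation}\label{eq:unfold}
 \langle f,[h,\chi]\rangle=\int_{\TT^d\times\RR}f(x,u)\,\overline{h(x)\chi(u)}\dd x\dd u .
\end{equation}
If this vanishes for all $h=e_k$ and all $\chi$, then $f=0$. This proves density.

Next let $\kappa(t)=\int\chi(u+t)\overline{\chi(u)}\dd u=\int e^{it\tau}w_\chi(\tau)\dd\tau$. By \eqref{eq:unfold} we have $\langle U_t[g,\chi],[h,\chi]\rangle=\sum_nC_n(t)$, where
\[
 C_n(t)=\int_{\TT^d}g(x+n\alpha)\overline{h(x)}\,\kappa\big(t-S_n\varphi(x)\big)\dd x=\int_\RR e^{it\tau}w_\chi(\tau)c_n^{g,h}(\varphi;\tau)\dd\tau .
\]
Since $\kappa$ has compact support, $\sum_n|C_n(t)|$ is bounded uniformly in $t$. Hence $\sum_n C_n$ converges in the space of tempered distributions. Taking Fourier transforms gives \eqref{eq:spectral}.
\end{proof}

To detect the multiplicity we use the unimodular functions
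\[
 g_{p,L}(x)=\exp\big(ipL\cos(2\pi x_1)\big),\qquad p,L=1,2,\dots
\]

\begin{lem}\label{lem:moments}
Let $F$ be $\alpha$-regularizing and let $\varphi_0:\TT^d\to\RR$ be continuous. Write $b_n^{g,h}(\tau)=c_n^{g,h}(\varphi_0+F;\tau)$, and let $|\tau|\ge\tau_0>0$.
\begin{itemize}
\item[\rm(i)] If $|g|,|h|\le1$, then $\EE|b_n^{g,h}(\tau)|^2\le P_n(\tau_0)$.
\item[\rm(ii)] For all $p,q\ge1$, the quantity
\[
 \sum_{n\in\ZZ}\EE\big|b_n^{g_{p,L},g_{q,L}}(\tau)-\mathbf 1_{\{n=0,\,p=q\}}\big|^2
\]
is at most $\sum_nP_n(\tau_0)$, and tends to zero as $L\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
The function $G(x)=e^{-i\tau S_n\varphi_0(x)}g(x+n\alpha)\overline{h(x)}$ is deterministic and $|G|\le1$. Therefore
\[
 \EE|b_n^{g,h}(\tau)|^2=\iint G(x)\overline{G(x')}\,e^{-\tau^2V_n(x-x')/2}\dd x\dd x'\le P_n(\tau_0).
\]

In (ii), the term with $n=0$ vanishes if $p=q$, so the bound follows from (i). Suppose that $n\neq0$ or $p\ne q$. Then $pe(n\alpha_1)-q\neq0$, because $\alpha_1$ is irrational. We have
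\[
 g_{p,L}(x+n\alpha)\overline{g_{q,L}(x)}=e^{iL\vartheta(x)},\qquad \vartheta(x)=\operatorname{Re}\big[(pe(n\alpha_1)-q)\,e(x_1)\big].
\]
The function $\vartheta$ is a non-zero multiple of a translated cosine. So the image under $\vartheta$ of the complex measure $e^{-i\tau S_n(\varphi_0+F)}\dd x$ is absolutely continuous. By the Riemann--Lebesgue lemma, $b_n^{g_{p,L},g_{q,L}}(\tau)\to0$ for every realization of $F$. These variables are bounded by $1$, so they tend to zero in $L^2(\PP)$. By (i), we may apply dominated convergence to the sum over $n$.
\end{proof}

\subsection{Countable Lebesgue spectrum}

\begin{thm}\label{thm:criterion}
Let $F$ be $\alpha$-regularizing and let $\varphi_0:\TT^d\to\RR$ be continuous. Outside a $\PP\otimes\dd m$-null subset of $\Omega\times\RR$, if $\varphi=\varphi_0+m+F$ is positive, then the special flow under $\varphi$ has countable Lebesgue spectrum.
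\end{thm}

\begin{proof}
\emph{Step 1: averaging in $m$.} We have $c_n^{g,h}(\varphi;\tau)=e^{-inm\tau}b_n^{g,h}(\tau)$. Let $I$ be a bounded interval, and let $K\subset\{|\tau|\ge\tau_0\}$ be compact, where $\tau_0>0$. Cover $I$ by intervals of length $2\pi/|\tau|$ and apply Parseval's identity. For $\tau\in K$ and any square summable sequence $(y_n)$, this gives
\begin{equation}\label{eq:parseval}
 \int_I\Big|\sum_ny_ne^{-inm\tau}\Big|^2\dd m\le\Big(|I|+\frac{2\pi}{\tau_0}\Big)\sum_n|y_n|^2 .
\end{equation}
Let $|g|,|h|\le1$. By \eqref{eq:parseval} and Lemma \ref{lem:moments}(i), the series
\[
 \Phi^{g,h}(m,\tau)=\sum_{n\in\ZZ}e^{-inm\tau}b_n^{g,h}(\tau)
\]
converges in $L^2(\Omega\times I\times K)$. Hence a subsequence of its symmetric partial sums converges in $L^2(K)$ at almost every point of $\Omega\times I$.

Now let $I$ and $K$ run through sequences exhausting $\RR$ and $\RR\setminus\{0\}$, and let $g,h$ run through the countable family $\{e_k\}\cup\{g_{p,L}\}$. We conclude from \eqref{eq:spectral} that, outside a single null subset of $\Omega\times\RR$ and whenever $\varphi>0$,
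\begin{equation}\label{eq:density}
 \sigma_{[g,\chi],[h,\chi]}(\dd\tau)=w_\chi(\tau)\,\Phi^{g,h}(m,\tau)\dd\tau\quad\text{on }\RR\setminus\{0\}
\end{equation}
for all such $g,h$ and all $\chi\in C_c^\infty(\RR)$.

\emph{Step 2: absolute continuity.} The functions whose spectral measure is absolutely continuous on $\RR\setminus\{0\}$ form a closed subspace. By \eqref{eq:density} and Lemma \ref{lem:spectral}, this subspace is all of $L^2(X_\varphi)$. By ergodicity, the spectral measure of a function in $L^2_0$ has no atom at $0$. The spectral theorem thus identifies $L^2_0$ with a direct integral $\int_\RR^\oplus\cH_\tau\dd\tau$ of separable Hilbert spaces, on which $U_t$ acts as multiplication by $e^{it\tau}$. It remains to prove that $\dim\cH_\tau=\infty$ for almost every $\tau$.

\emph{Step 3: multiplicity.} By \eqref{eq:parseval}, Lemma \ref{lem:moments}(ii) and dominated convergence in $\tau$,
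\[
 \Phi^{g_{p,L},g_{q,L}}\longrightarrow\mathbf 1_{\{p=q\}}\quad\text{in }L^2(\Omega\times I\times K)\quad\text{as }L\to\infty,
\]
for all $p,q,I,K$. Along a diagonal subsequence, the convergence holds almost everywhere on $\Omega\times\RR\times\RR$ for all $p,q$. Enlarge the null subset of $\Omega\times\RR$ accordingly. Then, for almost every $\tau$ and every $R\ge1$, there is an $L$ for which the matrix $\big(\Phi^{g_{p,L},g_{q,L}}(m,\tau)\big)_{1\le p,q\le R}$ is invertible.

Fix $\chi\neq0$. Its Fourier transform is entire, so $w_\chi>0$ almost everywhere. Let $\tau\mapsto f_{p,L}(\tau)\in\cH_\tau$ represent the projection of $[g_{p,L},\chi]$ on $L^2_0$. By \eqref{eq:density}, for almost every $\tau$ and all $p,q,L$,
\[
 \langle f_{p,L}(\tau),f_{q,L}(\tau)\rangle_{\cH_\tau}=w_\chi(\tau)\,\Phi^{g_{p,L},g_{q,L}}(m,\tau).
\]
Thus $\cH_\tau$ contains $R$ linearly independent vectors for every $R$.
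\end{proof}

\section{Regularizing fields}\label{sec:fields}

In this section we fix a non-resonant $\alpha$ and an exponent $0<\beta<\hat\omega(\alpha)$. We show that it suffices for $F$ to have amplitudes of size $|k|^{-\beta}$ on a very sparse set of frequencies.

\subsection{A chain of almost resonant frequencies}

Choose $\sigma\in(\beta,\hat\omega(\alpha))$, and then $\delta\in(0,\frac14)$ such that $(1+\delta)\beta/\sigma\le1-2\delta$. Let $T_0\ge2$ be so large that \eqref{eq:uniform} is solvable for every $T\ge T_0$. Given $T_{j-1}$, let $k_j\ne0$ solve \eqref{eq:uniform} with $T=T_{j-1}^{1+\delta}$, and put $T_j=\|k_j\cdot\alpha\|^{-1}$. Then
\begin{equation}\label{eq:chain}
 T_j\ge T_{j-1}^{1+\delta},\qquad|k_j|^\beta\le T_{j-1}^{1-2\delta},\qquad j\ge1 .
\end{equation}
We define amplitudes and widths by
\begin{equation}\label{eq:amplitudes}
 A_j=T_{j-1}^{2\delta-1}\le|k_j|^{-\beta},\qquad \ell_j=\frac{T_{j-1}}{2T_j}<\frac12 .
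\end{equation}
The next lemma gives the bounds one would expect if the numbers $k_j\cdot x$, each read with precision $\ell_j$, were independent digits of $x$.

\begin{lem}\label{lem:bohr}
Let $J\ge1$ and let $r_j\ge\ell_j$ for $1\le j\le J$. Set
\[
 B=\{x\in\TT^d:\ \|k_j\cdot x\|\le r_j\ \text{ for }1\le j\le J\}.
\]
Then, for every $N\ge1$,
\[
 |B|\le2\prod_{j=1}^J6r_j,\qquad\#\{N<n\le2N:\ n\alpha\in B\}\le T_0\Big(1+\frac{2N}{T_J}\Big)\prod_{j=1}^J\frac{3r_j}{\ell_j}.
\]
\end{lem}

\begin{proof}
Suppose that an integer $n$ satisfies $|n|\le T_J/2$ and $\|nk_j\cdot\alpha\|\le\ell_j$ for all $j\le J$. Whenever $|n|\le T_j/2$, \eqref{eq:elementary} gives $|n|/T_j=\|nk_j\cdot\alpha\|\le\ell_j$, that is, $|n|\le T_{j-1}/2$. By descending induction on $j$ we get $|n|\le T_0/2$.

Call a \emph{cell} any set $Q=\{x:\ k_j\cdot x\in I_j\text{ for }j\le J\}$, where $I_j\subset\TT$ is a closed arc of length $\ell_j$. If $x+n\alpha$ and $x+n'\alpha$ lie in $Q$ and $|n-n'|\le T_J/2$, then $|n-n'|\le T_0/2$ by the previous paragraph. Consequently, for every $x$, an interval of length $T_J/2$ contains at most $T_0/2+1\le T_0$ integers $n$ with $x+n\alpha\in Q$.

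We use this in two ways. Taking $x=0$ gives
\[
 \#\{N<n\le2N:\ n\alpha\in Q\}\le T_0(1+2N/T_J).
\]
Taking the interval $[0,T_J/2]$, which contains at least $T_J/2$ integers, and integrating in $x$ gives
\[
 |Q|\le\frac{2T_0}{T_J}=2\prod_{j=1}^J2\ell_j .
\]
Finally, $B$ is covered by at most $\prod_j\lceil2r_j/\ell_j\rceil\le\prod_j(3r_j/\ell_j)$ cells.
\end{proof}

\subsection{The counting estimate}

For $\lambda>0$, let $Z_n(\lambda)$ be the set of $z\in\TT^d$ such that
\begin{equation}\label{eq:Z}
 2^{-l\beta}A_j\,\frac{\|n2^lk_j\cdot\alpha\|}{\|2^lk_j\cdot\alpha\|}\,\|2^lk_j\cdot z\|\le\lambda\qquad\text{for all }j\ge1,\ l\ge0 .
\end{equation}

\begin{prop}\label{prop:count}
Suppose that $\alpha$ is Diophantine or that $\beta<1$. Then there is $\eta>0$ such that, for all large $N$,
\[
 \sum_{N<n\le2N}|Z_n(\log N)|\le N^{-\eta}.
\]
\end{prop}

\begin{proof}
Let $N$ be large and put $\lambda=\log N$. Choose $J\ge2$ such that
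\[
 T_{J-1}^{1-\delta}<N\le T_J^{1-\delta}.
\]
Using $T_{J-1}\ge2^{(1+\delta)^{J-1}}$ for the last inequality, we have
\begin{equation}\label{eq:scales}
 T_{J-1}\le N^2,\qquad T_J\ge N^{1+\delta},\qquad J\lesssim\log\log N .
\end{equation}
Throughout the proof, $N<n\le2N$ and $z\in Z_n(\lambda)$.

\emph{Step 1: the top digit.} We claim that there are $\eta_1>0$, independent of $N$, and $v>0$, independent of $n$ and $z$, such that
\begin{equation}\label{eq:top}
 \|k_J\cdot z\|\le v,\qquad v\Big(1+\frac N{T_{J-1}}\Big)\lesssim\lambda N^{-\eta_1}.
\end{equation}
By \eqref{eq:scales} we have $n\le T_J/2$, so $\|nk_J\cdot\alpha\|=n\|k_J\cdot\alpha\|$. Condition \eqref{eq:Z} with $j=J$ and $l=0$ gives $\|k_J\cdot z\|\le v_0:=\lambda/(A_JN)$. Moreover,
\begin{equation}\label{eq:v0}
 v_0\Big(1+\frac N{T_{J-1}}\Big)=\lambda T_{J-1}^{1-2\delta}\Big(\frac1N+\frac1{T_{J-1}}\Big)\le2\lambda T_{J-1}^{-\delta}.
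\end{equation}
So $v=v_0$ satisfies \eqref{eq:top} whenever $T_{J-1}$ is bounded below by a fixed positive power of $N$. If $\alpha$ is Diophantine with exponent $\nu$, this is always the case, because
\[
 N\le T_J\lesssim|k_J|^\nu\le T_{J-1}^{\nu/\beta}.
\]

It remains to consider $\beta<1$ and $T_{J-1}<N^{1/2}$. Choose $L=2^l$ with $\frac12N^{\delta/2}<L\le N^{\delta/2}$. By \eqref{eq:scales} we have $nL\le T_J/2$, so the quotient in \eqref{eq:Z}, for this $l$ and $j=J$, equals $n$. Hence $\|Lk_J\cdot z\|\le L^\beta v_0$. On the other hand $v_0\le\lambda N^{-1/2}$, so that $L\|k_J\cdot z\|\le Lv_0\le\frac12$. By \eqref{eq:elementary}, $\|Lk_J\cdot z\|=L\|k_J\cdot z\|$, and therefore
\[
 \|k_J\cdot z\|\le v:=L^{\beta-1}v_0 .
\]
By \eqref{eq:v0}, $v(1+N/T_{J-1})\le4\lambda N^{-(1-\beta)\delta/2}$. This proves the claim.

Put $r_J'=\max(v,\ell_J)$. Both $T_{J-1}$ and $N$ are at most $T_J^{1/(1+\delta)}$, whence
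\[
 \ell_J\Big(1+\frac N{T_{J-1}}\Big)=\frac{T_{J-1}+N}{2T_J}\le T_J^{-\delta/(1+\delta)}\le N^{-\delta}.
\]
With $\eta_2=\min(\eta_1,\delta)$ we obtain
\begin{equation}\label{eq:gain}
 \|k_J\cdot z\|\le r_J',\qquad r_J'\Big(1+\frac N{T_{J-1}}\Big)\lesssim\lambda N^{-\eta_2}.
\end{equation}

\emph{Step 2: the lower digits.} For $1\le j<J$, let $r_j$ be the smallest of the numbers $2^i\ell_j$, $i=0,1,\dots$, such that $\|nk_j\cdot\alpha\|\le r_j$. We call $(r_1,\dots,r_{J-1})$ the \emph{type} of $n$. We have $\ell_j\le r_j\le1$ and $\ell_j\ge1/T_j\ge N^{-2}$. So there are at most $(C\lambda)^{J-1}$ types.

Condition \eqref{eq:Z} with $l=0$ yields
\[
 \|nk_j\cdot\alpha\|\,\|k_j\cdot z\|\le\frac\lambda{A_jT_j}\le2\lambda\ell_j .
\]
It follows that
\begin{equation}\label{eq:lower}
 \|k_j\cdot z\|\le r_j':=\frac{4\lambda\ell_j}{r_j},\qquad1\le j<J .
\end{equation}
Indeed, if $r_j>\ell_j$, then $\|nk_j\cdot\alpha\|>r_j/2$. If $r_j=\ell_j$, then $r'_j=4\lambda$ and \eqref{eq:lower} is trivial. Note also that $r_j'\ge\ell_j$.

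\emph{Step 3: summation.} Fix a type. By Lemma \ref{lem:bohr}, applied with $J-1$ levels, the number of $n\in(N,2N]$ of this type is at most
\[
 T_0\Big(1+\frac{2N}{T_{J-1}}\Big)\prod_{j<J}\frac{3r_j}{\ell_j}.
\]
For each such $n$, apply Lemma \ref{lem:bohr} with $J$ levels and radii $r'_j$. By \eqref{eq:gain} and \eqref{eq:lower},
\[
 |Z_n(\lambda)|\le12\,r_J'\prod_{j<J}\frac{24\lambda\ell_j}{r_j}.
\]
In the product of these two bounds, the $r_j$ and $\ell_j$ cancel. Summing over the types and using \eqref{eq:gain}, we find
\[
 \sum_{N<n\le2N}|Z_n(\lambda)|\lesssim(C\lambda)^{J-1}(72\lambda)^{J-1}\,r_J'\Big(1+\frac N{T_{J-1}}\Big)\lesssim(C'\lambda)^{2J}N^{-\eta_2}.
\]
By \eqref{eq:scales}, $(C'\lambda)^{2J}\le\exp\big(C''(\log\log N)^2\big)$. The proposition follows with $\eta=\eta_2/2$.
\end{proof}

\begin{cor}\label{cor:regularizing}
Suppose that $\alpha$ is Diophantine or that $\beta<1$. Let $F$ be a Gaussian field whose amplitudes satisfy, for some $c>0$,
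\begin{equation}\label{eq:lowerbound}
 a_{2^lk_j}\ge c\,2^{-l\beta}A_j\qquad\text{for all }j\ge1,\ l\ge0 .
\end{equation}
Then $F$ is $\alpha$-regularizing.
\end{cor}

\begin{proof}
By \eqref{eq:elementary},
\[
 |D_n(k)|\,|e(k\cdot z)-1|\ge\frac{\|nk\cdot\alpha\|}{\|k\cdot\alpha\|}\,\|k\cdot z\| .
\]
If $z\notin Z_n(\lambda)$, a single term of \eqref{eq:variance} therefore gives $V_n(z)\ge c^2\lambda^2$. For $\tau>0$ and large $N$, Proposition \ref{prop:count} yields
\[
 \sum_{N<n\le2N}P_n(\tau)\le N^{-\eta}+Ne^{-c^2\tau^2(\log N)^2/2}.
\]
The right hand side is summable over the powers of two, and $P_{-n}=P_n$.
\end{proof}

\section{The spectrum of time changes}\label{sec:timechanges}

\subsection{Lebesgue spectrum below the critical regularity}

\begin{prop}\label{prop:field}
Let $\alpha$ and $s$ be as in Theorem \ref{thm:perturbation}. There is an $\alpha$-regularizing Gaussian field $F$ with $\sum_ka_k|k|^s<\infty$. Its series converges absolutely in $C^s(\TT^d)$ almost surely.
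\end{prop}

\begin{proof}
If $s<1$, choose $\beta\in(s,1)$. Otherwise choose $\beta\in(s,\hat\omega(\alpha))$. In both cases $\beta<\hat\omega(\alpha)$, and Corollary \ref{cor:regularizing} is applicable. Define
\[
 a_k=\sum_{(j,l):\ 2^lk_j=k}2^{-l\beta}A_j .
\]
These amplitudes satisfy \eqref{eq:lowerbound}. By \eqref{eq:amplitudes} we have $|k_j|^s\le A_j^{-s/\beta}$, so
\[
 \sum_ka_k|k|^s\le\sum_{l\ge0}2^{-l(\beta-s)}\sum_{j\ge1}A_j^{1-s/\beta}.
\]
This is finite by \eqref{eq:chain}. Since $\|e_k\|_{C^s}\lesssim|k|^s$, the sum of the $C^s$ norms of the terms of $F$ has finite expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perturbation}]
Let $F$ be given by Proposition \ref{prop:field}, and let $\zeta$ be an independent standard normal variable. Choose $\chi_0\in C_c^\infty((0,1))$ with integral $1$, and set
\[
 \Psi(x,y)=\zeta+\chi_0(y)F(x-y\alpha),\qquad x\in\TT^d,\ y\in[0,1).
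\]
The functions $\chi_0(y)e_k(x-y\alpha)$ are smooth on $\TT^{d+1}$, with $C^s$ norms $\lesssim|k|^s$. So $\Psi$ is the sum of a Gaussian series which converges absolutely in $C^s(\TT^{d+1})$ almost surely. In particular it takes values in a separable closed subspace, and its law is tight.

Let $\varphi_0$ be obtained from $\psi_0$ by \eqref{eq:roof}. The roof associated with $\psi_0+\eps\Psi$ is $\varphi_0+\eps\zeta+\eps F$. The field $\eps F$ is $\alpha$-regularizing, and $\eps\zeta$ is independent of it and has a density. We conclude by Theorem \ref{thm:criterion} and the isomorphism recalled in Appendix \ref{app:timechange}.
\end{proof}

\subsection{Rigidity at the critical regularity}

The following lemma serves as a substitute for the Denjoy--Koksma inequality.

\begin{lem}\label{lem:DK}
For almost every $\alpha\in\RR^d$, and for every irrational $\alpha$ if $d=1$, there are $C<\infty$ and integers $n_i\to\infty$ such that $n_i\alpha\to0$ in $\TT^d$ and
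\[
 |D_{n_i}(k)|\le C|k|^d\qquad\text{for all }i\text{ and all }k\ne0 .
\]
\end{lem}

\begin{proof}
For $\gamma>0$ and an integer $K\ge1$, let $E_K(\gamma)$ be the set of $\alpha\in\TT^d$ such that
\[
 \|k\cdot\alpha\|\ge\gamma|k|^{1-d}/K\qquad\text{for all }0<|k|<K .
\]
Its complement has measure at most $\sum_{0<|k|<K}2\gamma|k|^{1-d}/K\le C_d\gamma$. Thus $\limsup_KE_K(\gamma)$ has measure at least $1-C_d\gamma$. Letting $\gamma\to0$, we see that almost every $\alpha$ lies in $E_K(\gamma)$ for some $\gamma>0$ and infinitely many $K$. If $d=1$, every irrational $\alpha$ lies in $E_K(\frac12)$ whenever $K$ is the denominator of one of its convergents.

Let $\alpha\in E_K(\gamma)$. By Dirichlet's theorem there is $1\le n\le K^d$ with $\max_i\|n\alpha_i\|\le1/K$. For $|k|\ge K$ we have $|D_n(k)|\le n\le|k|^d$. For $0<|k|<K$, \eqref{eq:elementary} gives
\[
 |D_n(k)|\le\frac\pi2\,\frac{d|k|/K}{\gamma|k|^{1-d}/K}=\frac{\pi d}{2\gamma}|k|^d .
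\]
As $K\to\infty$ we have $n\alpha\to0$. Hence $n\to\infty$, since $\alpha$ is non-resonant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
(i) Almost every $\alpha$ is Diophantine, and $\hat\omega(\alpha)\ge d$. So Theorem \ref{thm:perturbation} applies for all $s<d$. If $d=1$, it applies for every irrational $\alpha$. Let $A$ be the set of positive $\psi\in C^s$ for which $\phi^\psi$ does not have countable Lebesgue spectrum. It is Borel by Lemma \ref{lem:borel}. The law of $\Psi$ is tight, and $\PP(\psi_0+\Psi\in A)=0$ for every $\psi_0\in C^s$. Hence $A$ is shy.

(ii) Let $\alpha$ and $(n_i)$ be as in Lemma \ref{lem:DK}. If $\psi\in C^d$, then its roof $\varphi$ is in $C^d$, so $\sum_k|k|^{2d}|\hat\varphi(k)|^2<\infty$. For each $k\neq0$ we have $D_{n_i}(k)\to0$. With $t_i=n_i\hat\varphi(0)$, dominated convergence gives
\[
 \|S_{n_i}\varphi-t_i\|_{L^2}^2=\sum_{k\ne0}|\hat\varphi(k)|^2|D_{n_i}(k)|^2\longrightarrow0 .
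\]
Let $f=[e_k,\chi]$, which is bounded, continuous and $\Gamma$-invariant. Then
\[
 U_{t_i}f(x,u)=f\big(x+n_i\alpha,\;u+t_i-S_{n_i}\varphi(x)\big)
\]
converges to $f$ in measure on $X_\varphi$, and hence in $L^2$. By the density statement of Lemma \ref{lem:spectral}, $U_{t_i}\to I$ strongly.

(iii) This is proved in Appendix \ref{app:kolmogorov}.
\end{proof}

\section{Fractional Gaussian roofs and skew products}\label{sec:examples}

Condition \eqref{eq:lowerbound} is only a lower bound on the amplitudes. Corollary \ref{cor:regularizing} therefore also applies to fields which charge all frequencies.

\begin{proof}[Proof of Theorem \ref{thm:fgf}]
Put $\beta=H+d/2$, so that $F^H$ has amplitudes $a_k=|k|_2^{-\beta}$.

Suppose that $H<d/2$. Then $\beta<d\le\hat\omega(\alpha)$, and $\beta<1$ if $d=1$. By \eqref{eq:amplitudes},
\[
 a_{2^lk_j}\ge d^{-\beta/2}2^{-l\beta}|k_j|^{-\beta}\ge d^{-\beta/2}2^{-l\beta}A_j .
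\]
Hence $F^H$ is $\alpha$-regularizing if $\alpha$ is Diophantine or $d=1$. Apply Theorem \ref{thm:criterion} with $\varphi_0=0$.

Suppose that $H>d/2$. Let $\alpha$ satisfy the full measure condition \eqref{eq:roth} of Appendix \ref{app:kolmogorov}, and choose $\nu\in(d,\beta)$. The points $k\cdot\alpha$, $|k|\le K$, are $cK^{-\nu}$-separated in $\TT$, and one of them is $0$. Thus $\sum_{0<|k|\le K}\|k\cdot\alpha\|^{-2}\lesssim K^{2\nu}$. Summing over dyadic shells, we get
\[
 \EE\sum_{k\ne0}\frac{|\widehat{F^H}(k)|^2}{\|k\cdot\alpha\|^2}\lesssim\sum_{i\ge0}2^{2i(\nu-\beta)}<\infty .
\]
So Lemma \ref{lem:kolmogorov} applies almost surely, for every $m>-\min F^H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:skew}]
Take $F$ from Proposition \ref{prop:field}, and let $U$ be the Koopman operator of the skew product. The subspace in question is the orthogonal sum of the invariant subspaces $\cH^{(l)}=\{g(x)e(ly):g\in L^2(\TT^d)\}$, $l\in\ZZ\setminus\{0\}$. Fix $l$ and identify $\cH^{(l)}$ with $L^2(\TT^d)$. In the notation of Lemma \ref{lem:moments}, applied to the field $\eps F$,
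\[
 \langle U^ng,h\rangle=b_n^{g,h}(-2\pi l).
\]
By Lemma \ref{lem:moments}(i), these sequences are almost surely square summable for all $g,h\in\{e_k\}\cup\{g_{p,L}\}$. The corresponding spectral measures have the densities $\sum_nb_n^{g,h}(-2\pi l)e(-n\theta)$ on $\TT$. In particular the spectrum on $\cH^{(l)}$ is absolutely continuous.

By Lemma \ref{lem:moments}(ii), the density for the pair $(g_{p,L},g_{q,L})$ tends to $\mathbf 1_{\{p=q\}}$ in $L^2(\Omega\times\TT)$. Along a subsequence it does so almost everywhere, for all $p,q$. As in Step 3 of the proof of Theorem \ref{thm:criterion}, almost every fibre then contains arbitrarily large families with invertible Gram matrix. So the multiplicity is infinite at almost every $\theta$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For almost every frequency, the typical spectrum of \eqref{eq:flow} changes from countable Lebesgue to discrete at exactly $d$ derivatives. On the two-torus, Lebesgue spectrum is typical in every H\"older class of exponent below one, whatever the slope. Some related cases are not settled here.

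The first concerns exceptional frequencies when $d\ge2$. For a Diophantine $\alpha$ with exponent $\nu$, we obtain Lebesgue spectrum for $s<\hat\omega(\alpha)$, and linearization gives discrete spectrum for $s>\nu$. These bounds meet for almost every $\alpha$. We do not determine the threshold on the null set where they differ.

For Liouville frequencies and $d\ge2$, our result covers only $s<1$. The Diophantine condition is used once, in Step 1 of Proposition \ref{prop:count}, to compare $T_{J-1}$ with $N$. The argument that replaces it gains a factor $L^{\beta-1}$, which is of no use when $\beta\ge1$.

Finally, Theorem \ref{thm:fgf} says nothing about $H=d/2$. We also do not know whether the flows constructed here are mixing of all orders.

\appendix

\section{Basic properties of time changes}\label{app:timechange}

For positive continuous $\psi$, the flow of \eqref{eq:flow} is
\[
 \phi_t^\psi(z)=z+\theta\,(\alpha,1),\qquad\text{where }\theta\text{ is determined by}\quad\int_0^\theta\psi\big(z+r(\alpha,1)\big)\dd r=t .
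\]
The first return map to $\TT^d\times\{0\}$ is $x\mapsto x+\alpha$, and the return time is the function $\varphi$ in \eqref{eq:roof}. The map $(x,u)\mapsto\phi^\psi_u(x,0)$ is a bijection from $X_\varphi$ to $\TT^{d+1}$. It carries $\dd x\dd u$ to $\psi\dd z$, and conjugates the special flow to $\phi^\psi$; see \cite{CFS}.

\begin{lem}\label{lem:borel}
The positive functions $\psi$ for which $\phi^\psi$ has countable Lebesgue spectrum form a Borel subset of $C(\TT^{d+1})$. The same is therefore true in each $C^s(\TT^{d+1})$.
\end{lem}

\begin{proof}
Let $\cU$ be the unitary group of $L^2(\TT^{d+1},\dd z)$ with the strong topology, which is a Polish group. The Koopman group of $\phi^\psi$ is unitarily equivalent to
\[
 W^\psi_tf=\psi^{1/2}\cdot\big(\psi^{-1/2}f\big)\circ\phi^\psi_t .
\]
By the formula for $\phi^\psi$, the map $\psi\mapsto W^\psi$ is continuous from the uniform topology to the Polish space $C(\RR;\cU)$, with the topology of locally uniform convergence. The group $\cU$ acts continuously on this space by conjugation. The flow has countable Lebesgue spectrum exactly when $W^\psi$ lies in one particular orbit. Every orbit of a continuous action of a Polish group on a Polish space is Borel \cite[Theorem 15.14]{Ke}.
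\end{proof}

\section{Kolmogorov's theorem above the critical regularity}\label{app:kolmogorov}

\begin{lem}\label{lem:kolmogorov}
Let $\varphi$ be positive and continuous, with $\sum_{k\ne0}|\hat\varphi(k)|^2\|k\cdot\alpha\|^{-2}<\infty$. Then the special flow under $\varphi$ has discrete spectrum.
\end{lem}

\begin{proof}
The real function $v=\sum_{k\ne0}\hat\varphi(k)(e(k\cdot\alpha)-1)^{-1}e_k$ belongs to $L^2$, and $\varphi=\hat\varphi(0)+v(\cdot+\alpha)-v$ almost everywhere. The measure preserving map $(x,u)\mapsto(x,u+v(x))$ commutes with vertical translations. It conjugates $\Gamma$ to $(x,u)\mapsto(x+\alpha,u-\hat\varphi(0))$. The flow is thus isomorphic to the special flow under a constant, which is a linear flow.
\end{proof}

By the Borel--Cantelli lemma, almost every $\alpha$ satisfies
\begin{equation}\label{eq:roth}
 \inf_{k\ne0}|k|^\nu\|k\cdot\alpha\|>0\qquad\text{for every }\nu>d .
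\end{equation}
If $\psi\in C^s$ with $s>d$, then $\varphi\in C^s$, and so $\sum_k|k|^{2\nu}|\hat\varphi(k)|^2<\infty$ for $\nu\in(d,s)$. Lemma \ref{lem:kolmogorov} now gives Theorem \ref{thm:threshold}(iii).

\end{document}
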